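\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{The Polyharmonic Dirichlet Problem on Chord-Arc Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
This article determines when the Dirichlet problem for $\Delta^m$ is solvable, in some $L_p$, on every bi-Lipschitz image of a ball in $\R^d$. This happens exactly when $(m-1)(d-2)=0$. Inside any chord-arc curve we prove solvability for all large $p$ and the Agmon--Miranda maximum principle, and we represent solutions by boundary layer potentials. For every $m\ge2$ and $d\ge3$ we construct a bi-Lipschitz ball on which solvability fails for all $p$, including $p=\infty$.
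\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with boundary $\Gamma$ and surface measure $\sigma$, and let $\delta(x)=\dist(x,\Gamma)$. We study the Dirichlet problem
\begin{equation}\label{DP}
\begin{cases}
\Delta^m u=0&\text{in }\Omega;\\
D^\beta u=D^\beta f&\text{on }\Gamma,\text{ for }|\beta|\le m-1.
\end{cases}
\end{equation}
For $f\in C_c^\infty(\R^d)$ it has a unique solution $u_f\in f+H_0^m(\Omega)$. The problem is \emph{solvable in $L_p$} if, for all such $f$,
\begin{equation}\label{Dp}
\|N(\nabla^{m-1}u_f)\|_{L_p(\Gamma)}\le C\|\nabla^{m-1}f\|_{L_p(\Gamma)},
\end{equation}
where $Nh(\xi)=\sup\{|h(x)|:x\in\Omega,\ |x-\xi|<2\delta(x)\}$ is the nontangential maximal function. For $p=\infty$ this is the maximum principle of Miranda \cite{Mi} and Agmon \cite{Ag}.

On Lipschitz domains, \eqref{Dp} holds for $p$ near $2$. This is due to Dahlberg \cite{Da} for $m=1$, to Dahlberg, Kenig and Verchota \cite{DKV} for $m=2$, and to Verchota \cite{Ve} for all $m$; see also \cite{PV1,Sh}. The maximum principle holds on Lipschitz domains when $d\le3$ and can fail when $d\ge4$ \cite{MR,PV2}. The survey \cite{BM} describes this theory.

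For the Laplacian, the boundary need not be locally a graph. Lavrentiev \cite{La} in the plane, and David--Jerison \cite{DJ} and Semmes \cite{Se} in all dimensions, showed that \eqref{Dp} holds for large $p$ on every \emph{chord-arc domain}, that is, on every nontangentially accessible domain with Ahlfors regular boundary. This line of work led to the geometric characterization of $L_p$ solvability in \cite{AHMMT}. It depends on the positivity of harmonic measure, which has no counterpart for $m\ge2$.

Much less is known for higher order equations on such domains. Mayboroda and Maz'ya \cite{MM} proved sharp bounds for polyharmonic functions with \emph{zero} boundary data on arbitrary domains. Hofmann, Martell and Mayboroda \cite{HMM} compared square functions with maximal functions on chord-arc domains. Neither result bounds a solution by its boundary data. Layer potential methods for operators without a maximum principle reach beyond Lipschitz graphs when the normal has small mean oscillation; see \cite{HMT} for second order systems. To our knowledge it has remained open, for each $m\ge2$ and $d\ge2$, whether the theorem of Lavrentiev, David--Jerison and Semmes holds for $\Delta^m$. We answer this question in all cases.

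\subsection{Motivation}
Hangelbroek and Lauve \cite{HL} solved \eqref{DP} in a half-space by boundary layer potentials that use at most $m-1$ derivatives of the fundamental solution. Hangelbroek \cite{Ha} did the same on smooth bounded domains. Their motivation is surface spline approximation, where such a representation identifies the part of a function responsible for boundary effects. The densities in the representation are dual to Dirichlet data, so their integrability is governed by estimates like \eqref{Dp}. To know how rough a boundary can carry such layers, one must decide whether \eqref{Dp} survives a bi-Lipschitz change of the domain.

\subsection{Solution}
A \emph{bi-Lipschitz ball} with constant $\Lambda$ is the image of a ball under a bijection of $\R^d$ which, together with its inverse, is $\Lambda$-Lipschitz. It is a chord-arc domain. In the plane, the bi-Lipschitz balls are exactly the interiors of chord-arc Jordan curves \cite{JK2,Tu}.

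\begin{theorem}\label{plane}
Let $\Omega\subset\R^2$ be a bi-Lipschitz ball with constant $\Lambda$. There is $p_0=p_0(\Lambda)<\infty$ such that \eqref{Dp} holds for every $m\ge2$ and every $p_0<p\le\infty$, with $C=C(m,p,\Lambda)$.
\end{theorem}

Existence and uniqueness for general $L_p$ data, and the layer potential representation, follow in Corollaries \ref{wellposed} and \ref{layers}.

\begin{theorem}\label{space}
Let $m\ge2$ and $d\ge3$. There are a bi-Lipschitz ball $\Omega\subset\R^d$, a compact set $K\subset\Omega$ and functions $f_n\in C_c^\infty(\R^d)$ such that
\[
\|f_n\|_{C^{m-1}(\R^d)}\le1\qquad\text{and}\qquad \sup_K|\nabla^{m-1}u_{f_n}|\to\infty .
\]
In particular, \eqref{Dp} fails on $\Omega$ for every $0<p\le\infty$.
\end{theorem}

With the known case $m=1$, these theorems show that \eqref{DP} is solvable in some $L_p$ on every bi-Lipschitz ball if and only if $(m-1)(d-2)=0$.

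Theorem \ref{plane} rests on a quadratic expression in the derivatives of a planar polyharmonic function which is always subharmonic. It lets harmonic measure control the polyharmonic problem. For Theorem \ref{space} we attach a nearly spherical cavity to a half-space through a small window. This increases the total variation of the Poisson kernel, because of a coefficient proportional to $(m-1)(d-2)$. We then repeat the perturbation on smaller and smaller scales, an idea taken from Wolff's work on harmonic gradients \cite{Wo}.

\subsection{Outline}
Section \ref{S2} collects notation and the results we quote. Section \ref{S3} introduces the subharmonic function and uses it to estimate Green potentials. Section \ref{S4} proves Theorem \ref{plane} and its corollaries. Section \ref{S5} constructs the perturbation of the half-space, and Section \ref{S6} iterates it to prove Theorem \ref{space}. These two sections are independent of Sections \ref{S3} and \ref{S4}.

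\section{Background and basic assumptions}\label{S2}

\subsubsection*{Energy}
From now on $m\ge2$, and \emph{polyharmonic} means annihilated by $\Delta^m$. We write $\nabla^ku$ for the tensor of all derivatives of order $k$, and
\[
\E(u,v)=\int\nabla^mu\cdot\nabla^mv,\qquad \|v\|=\E(v,v)^{1/2}.
\]
Functions with zero Dirichlet data are extended by zero. The solution $v\in H^m_0(\Omega)$ of $(-\Delta)^mv=s$ is denoted by $Gs=G_\Omega s$. If $\psi\in C_c^\infty(\Omega)$ and $f=0$ on $\supp\psi$, then
\begin{equation}\label{dual}
\int u_f\,\psi=\E(u_f-f,G\psi)=-\E(G\psi,f).
\end{equation}

\subsubsection*{Plane domains}
In Sections \ref{S3} and \ref{S4} we may assume, after a dilation, that $\Omega=\Psi(\D)$, where $\D$ is the unit disk and $\Psi$ is $\Lambda$-bi-Lipschitz. Constants there depend only on $m$, $\Lambda$ and the exponents. We use the Wirtinger derivatives $\partial,\db$, so that $\Delta=4\partial\db$. For $y\in\Omega$ put
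\[
B_y=B(y,\delta(y)/2),\qquad \Gamma_y=\Gamma\cap B(y,2\delta(y)).
\]
Let $x_0=\Psi(0)$ and $B_*=B(x_0,\delta(x_0)/4)$.

For $\xi\in\Gamma$ let the cone $\cone(\xi)$ be the image under $\Psi$ of the open convex hull of $\Psi^{-1}(\xi)$ and $r_*\D$. We fix $r_*<1$ so close to $1$ that $B_y\subset\cone(\xi)$ whenever $\xi\in\Gamma_y$, and that every cone contains $B_{x_0}$. A change of aperture changes $L_p(\Gamma)$ norms of maximal and square functions by bounded factors, so we may define $N$ with these cones. Each $x\in\cone(\xi)$ is joined within $\cone(\xi)$ to $\xi$ by a path of length at most $C\delta(x)$. It is also joined within $\cone(\xi)$ to $x_0$ by a path along which $\int\delta^{-k}\le C_k\delta(x)^{1-k}$ for $k\ge2$. Both paths are images of segments.

\subsubsection*{Harmonic measure}
Let $g(x,y)$ be the Green function of $-\Delta$ in $\Omega$, let $\omega^x$ be harmonic measure, and put $\omega=\omega^{x_0}$. We use the following classical facts \cite{JK1,JK2,La}. The measure $\omega$ is doubling, and there is $\theta=\theta(\Lambda)\in(0,1]$ such that
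\begin{equation}\label{Ainf}
\omega(E)\le C\bigl(\sigma(E)/R\bigr)^{\theta}\,\omega(B(\xi,R))
\end{equation}
for $\xi\in\Gamma$, $R\le\operatorname{diam}\Omega$ and $E\subset\Gamma\cap B(\xi,R)$. For all $x,y\in\Omega$,
\begin{equation}\label{CFMS}
\omega(\Gamma_y)\le Cg(x_0,y),\qquad \delta(y)^{-2}\int_{B_y}g(x,\cdot)\le C\omega^x(\Gamma_y).
\end{equation}
Finally, $\int h\dif\omega^x\le CM_\omega h(\xi)$ for $x\in\cone(\xi)$ and $h\ge0$. Here $M_\omega$ is the Hardy--Littlewood maximal operator of $\omega$, which is of weak type $(1,1)$.

\subsubsection*{Square functions}
Let $Sh(\xi)=(\int_{\cone(\xi)}|\nabla h|^2)^{1/2}$. If $u$ is polyharmonic in $\Omega$, $h=\nabla^{m-1}u$ and $1<q<\infty$, then
\begin{equation}\label{SN}
\|Nh\|_{L_q(\Gamma)}\approx\|Sh\|_{L_q(\Gamma)}+|h(x_0)|.
\end{equation}
This was proved for Lipschitz domains in \cite{DKPV} and extended to chord-arc domains in \cite{HMM}. (The planar statement also follows from the three-dimensional one, applied in $\Omega\times(0,1)$.)

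\subsubsection*{Smooth boundaries}
On a smooth boundary with inner normal $\nu$ we write $\lambda_j=\partial_\nu^j$. We call $f$ \emph{pinned} if $\lambda_jf=0$ for $j\le m-2$. Suppose $f$ is smooth, pinned and compactly supported, and that near $\supp f$ the function $w$ is polyharmonic with zero Dirichlet data. Integration by parts gives
\begin{equation}\label{green}
-\E(w,f)=\int\lambda_mw\;\lambda_{m-1}f\dif\sigma .
\end{equation}
Every smooth, compactly supported $\varphi$ on the boundary equals $\lambda_{m-1}f$ for a pinned $f\in C^\infty_c(\R^d)$ with $\|f\|_{C^{m-1}}\le C(m,d)\|\varphi\|_\infty$. Indeed, extend $\varphi$ constantly along normals and multiply by $\zeta(r/t)r^{m-1}/(m-1)!$, where $r$ is the signed distance, $\zeta$ is a cut-off and $t$ is small.

\subsubsection*{Varying domains}
For an open set $T$ with nonempty exterior, let $\HH(T)$ be the completion of $C_c^\infty(T)$ under $\|\cdot\|$. We write $T_j\to T$ if every element of $\HH(T)$ is a limit of elements of $\HH(T_j)$, and every weak limit point of elements of $\HH(T_j)$ lies in $\HH(T)$. The orthogonal projections onto these spaces then converge strongly, so solutions of Dirichlet problems converge in energy. By boundary regularity \cite{ADN}, they converge with all derivatives wherever the boundaries and data converge smoothly. We have $T_j\to T$ in two standard cases:
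\begin{itemize}
\item[(i)] $T_j\subset T$, and each compact subset of $T$ lies in $T_j$ for large $j$;
\item[(ii)] $T$ is smooth, and $T_j$ differs from $T$ only in shrinking neighborhoods of a compact part of $\partial T$.
\end{itemize}

\section{A subharmonic function and Green potentials}\label{S3}

\subsection{The subharmonic function}
For a smooth real function $v$ in the plane, define
\[
P(v)=\frac{4^m}{8}\sum_{j,k=0}^{m-1}(-1)^{m-1+j+k}\,(\partial^j\db^kv)\,(\partial^{m-1-j}\db^{m-1-k}v).
\]
When $m=2$ this is Miranda's function $|\nabla v|^2-v\Delta v$ \cite{Mi}. Integrating the next identity against $g$ gives a weighted positivity property of the kind used, with other weights, in \cite{MM,PV1}.

\begin{lemma}\label{Pf}
The function $P=P(v)$ is real, and
\begin{align}
\Delta P&=4^m|\partial^mv|^2-v\,(-\Delta)^mv,\label{P1}\\
P&\ge c|\nabla^{m-1}v|^2-C\sum_{j=0}^{m-2}|\nabla^jv|\,|\nabla^{2m-2-j}v|.\label{P2}
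\end{align}
\end{lemma}

\begin{proof}
Conjugation interchanges $j$ and $k$, so $P$ is real. The terms with $j+k=m-1$ are $|\partial^j\db^kv|^2$, which gives \eqref{P2}. Let subscripts $1,2$ indicate the factor on which a derivative acts. Since $(\partial_1+\partial_2)\sum_j(-\partial_1)^j\partial_2^{m-1-j}=\partial_2^m-(-\partial_1)^m$, applying $\partial\db$ to the sum produces
\[
(-1)^{m-1}\bigl(\partial_2^m-(-\partial_1)^m\bigr)\bigl(\db_2^m-(-\db_1)^m\bigr)(v\otimes v)=2|\partial^mv|^2-2v\,(-\partial\db)^mv .
\]
This is \eqref{P1}.
\end{proof}

We also need a standard decay estimate.

\begin{lemma}\label{decay}
There is $\alpha>0$ such that, if $z\in\Omega$ and $v\in H_0^m(\Omega)$ is polyharmonic in $\Omega\cap B(z,r)$, then
\[
|v(z)|\le C\bigl(\delta(z)/r\bigr)^{m-1+\alpha}\sup_{B(z,r)}|v| .
\]
\end{lemma}

\begin{proof}
We may assume $\delta(z)<r/8$. Let $\xi\in\Gamma$ be nearest to $z$, and let $e(t)=\int_{B(\xi,t)}|\nabla^mv|^2$. The function $v$ vanishes on a fixed fraction of each annulus $B(\xi,2t)\setminus B(\xi,t)$. Testing the equation with a cut-off times $v$, and using Poincar\'e's inequality on the annulus, gives $e(t)\le C(e(2t)-e(t))$ for $t\le r/4$. Hence $e(t)\le C(t/r)^{2\alpha}e(r/4)$. Sobolev's inequality gives $|v(z)|\le C\delta(z)^{m-1}e(2\delta(z))^{1/2}$, and Caccioppoli's gives $e(r/4)^{1/2}\le Cr^{1-m}\sup_{B(z,r)}|v|$.
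\end{proof}

\subsection{Green potentials}
We consider sources of the following form.

\begin{condition}[Separated sources]\label{sep}
The points $y_1,\dots,y_n\in\Omega$ are such that the disks $B(y_i,2\delta(y_i))$ are disjoint, and the real function $s\in C_c^\infty(\Omega)$ satisfies $|s|\le\sum_i\delta(y_i)^{-m-1}1_{B_{y_i}}$. We put $E=\bigcup_i\Gamma_{y_i}$.
\end{condition}

\begin{proposition}\label{key}
Under Condition \ref{sep}, for every $x\in\Omega$,
\[
|Gs(x)|\le C\delta(x)^{m-1}\bigl(\omega(E)/\omega(\Gamma_x)\bigr)^{1/2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Weighted energy.} Fix $\eta\in C_c^\infty(B_{x_0})$ with $1_{B_*}\le\eta\le1$. For a constant $t>0$ chosen below, let $v\in H^m_0(\Omega)$ solve
\[
(-\Delta)^mv=s-t\eta v .
\]
By Lemma \ref{decay} and interior estimates, $\nabla^jv=O(\delta^{m-1-j+\alpha})$ for all $j$, with constants depending for now on $s$. So $\nabla^{m-1}v$ is bounded, and $P=P(v)$ tends to zero at $\Gamma$. By \eqref{P1} and the Riesz representation theorem,
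\begin{equation}\label{riesz}
P(x)+\int g(x,\cdot)\bigl(4^m|\partial^mv|^2+t\eta v^2\bigr)=\int g(x,\cdot)\,vs .
\end{equation}

Let $\mu\in C_c^\infty(B_*)$ be a fixed probability density, radial about $x_0$, and let $g_\mu=\int g(x,\cdot)\mu(x)\dif x$. Then $g_\mu(y)\ge c\,\omega(\Gamma_y)$ by \eqref{CFMS}. Integration by parts shows that $|\int\mu P|\le C\|v\|^2_{H^{m-1}(B_*)}$.

Because $v$ is real, each $\partial^j\db^kv$ with $j+k=2m-1$ is a derivative of order $m-1$ of $\partial^mv$ or of its conjugate. As in the usual proof of Korn's inequality, Ne\v cas' inequality on a disk therefore gives
\[
\|v\|_{H^m(B_{x_0})}\le C\bigl(\|\partial^mv\|_{L_2(B_{x_0})}+\|v\|_{L_2(B_*)}\bigr).
\]
Now integrate \eqref{riesz} against $\mu$, and use $\|v\|_{H^{m-1}(B_*)}^2\le\epsilon\|v\|^2_{H^m(B_*)}+C_\epsilon\|v\|^2_{L_2(B_*)}$. For $\epsilon$ small and $t=t(m,\Lambda)$ large, the term $\int\mu P$ is absorbed. With Sobolev's inequality we obtain
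\begin{equation}\label{wen}
\int_\Omega\omega(\Gamma_y)|\partial^mv(y)|^2\dif y+\sup_{B_{x_0}}|v|^2\le CI,\qquad I:=\int g_\mu|vs| .
\end{equation}

\emph{Step 2: Bounds on cones.} Let $V=N(\nabla^{m-1}v)$, a bounded function. Integration from the vertex gives
\begin{equation}\label{low}
|\nabla^jv(x)|\le C\delta(x)^{m-1-j}V(\xi),\qquad x\in\cone(\xi),\quad j\le m-1 .
\end{equation}
Put
\[
H(\xi)=I^{1/2}+\sup_{x\in\cone(\xi)}\Bigl(\|\partial^mv\|_{L_2(B_x)}+\delta(x)^{m+1}\sup_{B_x}|s|\Bigr).
\]
The term containing $s$ is bounded, and it vanishes unless $\xi$ lies in some $B(y_i,C\delta(y_i))$. So Fubini's theorem, doubling and \eqref{wen} give
\begin{equation}\label{Hb}
\int H^2\dif\omega\le C\bigl(I+\omega(E)\bigr).
\end{equation}

The function $\partial^mv$ satisfies the elliptic equation $\db^m(\partial^mv)=(-4)^{-m}(s-t\eta v)$. Interior estimates bound its derivatives of order $m-1$ by $C\delta^{-m}H(\xi)$ on $\cone(\xi)$. Since $v$ is real, $\nabla^{2m-1}v$ obeys the same bound. Also $|\nabla^jv(x_0)|\le CH(\xi)$ for $j\le 2m-1$, by \eqref{wen} and interior estimates. Integrating repeatedly from $x_0$, we find
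\begin{equation}\label{high}
|\nabla^jv(x)|\le C\delta(x)^{m-1-j}H(\xi),\qquad x\in\cone(\xi),\quad m\le j\le 2m-1 .
\end{equation}
By \eqref{P2}, \eqref{low} and \eqref{high}, we have $|\nabla^{m-1}v|^2\le C\max(P,0)+CV(\xi)H(\xi)$ on $\cone(\xi)$.

\emph{Step 3: Closing the estimate.} By \eqref{low}, $|vs|\le C\delta(y_i)^{-2}\inf_{\Gamma_{y_i}}V$ on $B_{y_i}$. Hence \eqref{riesz} and \eqref{CFMS} yield
\[
P(x)\le\int g(x,\cdot)|vs|\le C\int_EV\dif\omega^x .
\]
Integrating the second inequality against $\mu$ gives $I\le C\int_EV\dif\omega$. Combining the bound for $P$ with Step 2 gives
\[
V^2\le CM_\omega(V1_E)+CH^2 .
\]
Let $A^2=\sup_{\tau>0}\tau^2\omega\{V>\tau\}$, which is finite. Then $\int_EV\dif\omega\le2A\,\omega(E)^{1/2}$. The weak type inequality and \eqref{Hb} now give
\[
A^2\le CA\,\omega(E)^{1/2}+C\omega(E).
\]
So $A^2+I\le C\omega(E)$. By \eqref{low},
\[
|v(x)|\le C\delta(x)^{m-1}\inf_{\Gamma_x}V\le C\delta(x)^{m-1}A\,\omega(\Gamma_x)^{-1/2}.
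\]
Finally $Gs=v+G(t\eta v)$. The last term is at most $CI^{1/2}\delta^{m-1}$, by \eqref{wen}, the energy estimate and Lemma \ref{decay}.
\end{proof}

\section{The solution in the plane}\label{S4}

Let $p_0=2/\theta$, with $\theta$ from \eqref{Ainf}. Fix $p_0<p<\infty$, and let $q$ be the conjugate exponent.

\subsection{Boundary regularity of the Green function}
Fix $x\in\Omega$ and $\psi\in C_c^\infty(B_x)$ with $|\psi|\le\delta(x)^{-m-1}$, and let $w=G\psi$. For $\xi\in\Gamma$ put $R=|x-\xi|$ and
\[
D_\xi=\Psi\bigl(\D\cap B(\Psi^{-1}(\xi),R/(8\Lambda))\bigr).
\]
This is a bi-Lipschitz ball with constant at most $C\Lambda$, and
\[
\Omega\cap B(\xi,R/(8\Lambda^2))\subset D_\xi\subset B(\xi,R/8).
\]
In particular $w$ is polyharmonic in $D_\xi$. Let $N_\xi$ be the nontangential maximal operator of $D_\xi$.

\begin{lemma}\label{RH}
We have $\|N_\xi(\nabla^mw)\|_{L_q(\partial D_\xi)}\le C(\delta(x)/R)^\alpha R^{-1/p}$.
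\end{lemma}

\begin{proof}
Take points $y_i\in D_\xi$ and a source $s$ satisfying Condition \ref{sep}. Put $v=Gs$, $\ell=\sum_i\delta(y_i)$ and $\kappa=(\ell/R)^{\theta/2}$. By Proposition \ref{key}, \eqref{Ainf} and doubling, there is $a=a(\Lambda)>0$ such that
\begin{equation}\label{crude}
|v(z)|\le C\kappa R^{m-1}\bigl(R/\delta(z)\bigr)^a,\qquad z\in\Omega\cap B(x,R).
\end{equation}

We remove the last factor near $x$. The source vanishes on $B'=B(x,3R/4)$. Let $\rho=\dist(\cdot,\partial B')$, and let $z$ maximize $\rho^a|v|$ over $B'$. We may assume the maximum is positive. Then $|v|\le2^a|v(z)|$ on $B(z,\rho(z)/2)$, so Lemma \ref{decay} forces $\delta(z)\ge c\rho(z)$. By \eqref{crude}, the maximum is at most $C\kappa R^{m-1+a}$. Thus $|v|\le C\kappa R^{m-1}$ on $B(x,5R/8)$. Another application of Lemma \ref{decay} gives $|v|\le C\kappa\,\delta(x)^{m-1}b$ on $B_x$, where $b=(\delta(x)/R)^\alpha$.

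Therefore $|\int ws|=|\int v\psi|\le C\kappa b$. Take the supremum over $s$, and use interior estimates for $w$ in each $B_{y_i}$. This gives
\begin{equation}\label{sum}
\sum_i\delta(y_i)|\nabla^mw(y_i)|\le Cb\,(\ell/R)^{\theta/2}.
\end{equation}

Let $\tau>0$. The set where $N_\xi(\nabla^mw)>\tau$ is covered by the disks $B(y,C\delta(y))$ with $y\in D_\xi$ and $|\nabla^mw(y)|>\tau$. Apply \eqref{sum} to finite disjoint subfamilies of these disks. For each of them, $\ell\le CR(b/(\tau R))^{q_0}$, where $1/q_0=1-\theta/2$. By Vitali's lemma and the Ahlfors regularity of $\partial D_\xi$, the length of the set obeys the same bound. Since $q<q_0$ and $\partial D_\xi$ has length at most $CR$, integration in $\tau$ completes the proof.
\end{proof}

\subsection{Conjugate functions}
The next lemma replaces Green's formula on a rough boundary.

\begin{lemma}\label{conj}
Let $D$ be a bi-Lipschitz ball in the plane, and let $w\in H^m(D)$ be real and polyharmonic. For $f\in C^\infty(\R^2)$,
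\[
\Bigl|\int_D\partial^mw\;\db^mf\Bigr|\le C\|N(\nabla^mw)\|_{L_q(\partial D)}\|\nabla^{m-1}f\|_{L_p(\partial D)} .
\]
\end{lemma}

\begin{proof}
The inequality is invariant under dilations and translations, so we may take $D=\Omega$ and $x_0=0$. As $\db^m\partial^mw=0$, we can write $\partial^mw=\sum_{k<m}\bar z^kh_k(z)$ with $h_k$ holomorphic. Let $U=\sum_{k<m}\bar z^kH_k(z)$, where $H_k^{(m)}=h_k$ and $H_k$ vanishes to order $m$ at $0$. Then
\[
\db^mU=0,\qquad \partial^mU=\partial^mw .
\]
Consequently $|\nabla^{2m}U|\le C|\nabla^{2m}w|$. On $B_*$, the derivatives of $U$ of order at most $2m$ are bounded by $C\inf_\Gamma N(\nabla^mw)$.

For $k\ge0$ we have Hardy's inequality
\[
\int_{\cone(\xi)}\delta^{2k}|h|^2\le C\int_{\cone(\xi)}\delta^{2k+2}|\nabla h|^2+C\sup_{B_*}|h|^2 .
\]
(Transfer it to $\D$ and use polar coordinates at the vertex.) Applying it $m-1$ times, and then using interior estimates for $w$, we get
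\[
S(\nabla^mU)\le C\tilde S(\nabla^mw)+C\inf_\Gamma N(\nabla^mw),
\]
where $\tilde S$ has a wider aperture. By \eqref{SN}, applied to the first derivatives of $w$, $\operatorname{Re}U$ and $\operatorname{Im}U$,
\[
\|N(\nabla^mU)\|_{L_q}\le C\|N(\nabla^mw)\|_{L_q}.
\]

Put $U_j=\partial^{m-1-j}\db^jU$ and $f_j=\db^{m-1-j}\partial^jf$. The following sum telescopes:
\[
\sum_{j=0}^{m-1}\mathrm dU_j\wedge\mathrm df_j=(\partial^mU\,\db^mf-\db^mU\,\partial^mf)\dif z\wedge\mathrm d\bar z=\partial^mw\,\db^mf\dif z\wedge\mathrm d\bar z .
\]
By Stokes' theorem, its integral over $\Psi(t\D)$, $t<1$, is $-\sum_j\oint f_j\dif U_j$. Bound $\mathrm dU_j$ by $N(\nabla^mU)$, apply H\"older's inequality, and let $t\to1$.
\end{proof}

\subsection{Proof of Theorem \ref{plane}}
We claim that for $x\in\Omega$,
\begin{equation}\label{pointwise}
|\nabla^{m-1}u_f(x)|\le C\sum_{k\ge1}2^{-k\alpha}\Bigl(\frac1{2^k\delta(x)}\int_{\Gamma\cap B(x,2^k\delta(x))}|\nabla^{m-1}f|^p\dif\sigma\Bigr)^{1/p}.
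\end{equation}
Subtracting a polynomial of degree $m-2$ from $f$ changes neither side. So we may assume that $f$ vanishes to order $m-1$ at a point of $\Gamma$ nearest to $x$. Integration along the chord-arc curve $\Gamma$ then gives, for $R\ge\delta(x)$ and $j\le m-2$,
\begin{equation}\label{along}
\sup_{\Gamma\cap B(x,2R)}|\nabla^jf|\le CR^{m-2-j}\int_{\Gamma\cap B(x,CR)}|\nabla^{m-1}f|\dif\sigma .
\end{equation}

Choose finitely many $\xi_i\in\Gamma$, with $R_i=|x-\xi_i|$, and functions $\chi_i\in C_c^\infty(B(\xi_i,R_i/(8\Lambda^2)))$ such that $\sum\chi_i=1$ near $\Gamma$ and $|\nabla^k\chi_i|\le C_kR_i^{-k}$. We can arrange that boundedly many $R_i$ lie in each dyadic interval. The function $\sum\chi_if$ has the same Dirichlet data as $f$, and it vanishes on $B_x$. Let $\psi$ and $w$ be as in Lemma \ref{RH}. By \eqref{dual} and Plancherel's theorem,
\[
\int u_f\,\psi=-\sum_i\E(w,\chi_if)=-4^m\sum_i\int_{D_{\xi_i}}\partial^mw\;\db^m(\chi_if).
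\]
On $\partial D_{\xi_i}$ the function $\nabla^{m-1}(\chi_if)$ is supported in $\Gamma$. By Lemmas \ref{RH} and \ref{conj} and by \eqref{along}, the $i$th term is at most
\[
C(\delta(x)/R_i)^\alpha R_i^{-1/p}\|\nabla^{m-1}f\|_{L_p(\Gamma\cap B(x,CR_i))}.
\]
The supremum of $|\int u_f\psi|$ over $\psi$ is $\delta(x)^{-m-1}\int_{B_x}|u_f|$, and this dominates $|\nabla^{m-1}u_f(x)|$. So \eqref{pointwise} holds.

It follows that $N(\nabla^{m-1}u_f)\le C(M|\nabla^{m-1}f|^p)^{1/p}$, where $M$ is the maximal operator for arc length. This gives \eqref{Dp} for every exponent in $(p,\infty]$. Since $p>p_0$ was arbitrary, the theorem follows.\qed

\subsection{General data and layer potentials}
In the next two statements $\Omega$ is as in Theorem \ref{plane}, and $p_0<p<\infty$.

\begin{corollary}\label{wellposed}
Let $(f_\beta)_{|\beta|\le m-1}$ be an $L_p(\Gamma)$ limit of arrays $(D^\beta f|_\Gamma)$ with $f$ smooth. There is exactly one polyharmonic $u$ in $\Omega$ such that $N(\nabla^{m-1}u)\in L_p(\Gamma)$ and $D^\beta u\to f_\beta$ nontangentially almost everywhere.
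\end{corollary}

\begin{proof}
Let $f$ be smooth. Apply \eqref{pointwise} to $f$ minus its Taylor polynomial of degree $m-1$ at a boundary point. This shows that $\nabla^{m-1}u_f$ attains its data continuously. The lower derivatives do so by Sobolev's theorem. Integrating along cones, we deduce from \eqref{Dp} that
\begin{equation}\label{full}
\sum_{j<m}\|N(\nabla^ju_f)\|_{L_p}\le C\sum_{j<m}\|\nabla^jf\|_{L_p(\Gamma)}.
\end{equation}
Existence follows by passing to the limit.

If $u$ has zero data, apply \eqref{Dp} to $u$ in $\Psi(t\D)$, where the constant is the same, and let $t\to1$. By dominated convergence $\nabla^{m-1}u=0$, and hence $u=0$.
\end{proof}

Let $\phi$ be the standard fundamental solution of $(-\Delta)^m$ in $\R^2$. The next result gives chord-arc versions of the representations sought in \cite{HL}.

\begin{corollary}\label{layers}
Let $f\in C_c^\infty(\R^2)$. On $\Omega$, each of the functions $u_f$ and $f-\phi*(1_\Omega(-\Delta)^mf)$ has the form
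\[
\pi(x)+\sum_{|\beta|\le m-1}\int_\Gamma g_\beta(y)\,D^\beta\phi(x-y)\dif\sigma(y),
\]
with densities $g_\beta\in L_q(\Gamma)$ and a polynomial $\pi$ of degree at most $2m-2$.
\end{corollary}

\begin{proof}
Let $h=(-\Delta)^mf$, and let $v_1=u_f-f\in H^m_0(\Omega)$. For a test function $\varphi$,
\[
\E(v_1,\varphi)=\E(v_1,\varphi-u_\varphi)=-\int_\Omega h\varphi+\int_\Omega hu_\varphi .
\]
By \eqref{full} and the Hahn--Banach theorem, $(-\Delta)^mv_1+1_\Omega h$ is a \emph{layer}, that is, a distribution $\sum_{|\beta|<m}D^\beta(g_\beta\sigma)$ with $g_\beta\in L_q(\Gamma)$.

Assume $0\in\Omega$. Inversion maps the exterior of $\Omega$ onto a bi-Lipschitz ball with the origin removed. The Kelvin transform $v\mapsto|x|^{2m-2}v(x/|x|^2)$ intertwines $\Delta^m$ with a smooth multiple of itself and preserves layers. So the same argument, with $p_0$ increased if necessary, gives $v_2=O(|x|^{2m-2})$, vanishing in $\Omega$, such that $(-\Delta)^mv_2+1_{\R^2\setminus\Omega}\,h$ is a layer.

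Each of $f+v_1+v_2$ and $f+v_2$ differs from the convolution of $\phi$ with its own $(-\Delta)^m$ by an entire polyharmonic function. That function is $O(|x|^{2m-2}\log|x|)$, so it is a polynomial of degree at most $2m-2$. Restrict to $\Omega$.
\end{proof}

\section{A half-space with cavities}\label{S5}

Now let $d\ge3$. Write $x=(x',x_d)$ and $B_r=B(0,r)$, let $\R^d_+=\{x_d>0\}$, and put
\[
Y=\frac{x_d^{m-1}}{(m-1)!},\qquad Y_+=\frac{\max(x_d,0)^m}{m!}.
\]
If an open set $T$ agrees with $\R^d_+$ outside a bounded set, let $W=W_T$ be the polyharmonic function in $T$ with zero Dirichlet data and $\|W-Y_+\|<\infty$. Precisely, $W\in(1-\chi)Y_++\HH(T)$, where the cut-off $\chi$ equals $1$ near the modified part of the boundary. For the half-space, $\lambda_mW=1$.

A \emph{model} is a set $\Psi(\R^d_+)$, where $\Psi$ is a smooth diffeomorphism of $\R^d$ equal to the identity outside a compact set. The goal of this section is the following building block.

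\begin{proposition}\label{block}
There are a model $T=\Psi(\R^d_+)$, with $\Psi$ supported in $B_1$, and $F\in C_c^\infty(B_1)$ such that:
\begin{enumerate}
\item $Y+F$ is pinned on $\partial T$, and $|\lambda_{m-1}(Y+F)|\le1$;
\item $\Psi^{-1}$ is a rigid motion near each point of $\supp\lambda_{m-1}(Y+F)$;
\item $\gamma:=-\E(W_T,F)>0$.
\end{enumerate}
\end{proposition}

\subsection{The cavity}
The hypothesis $(m-1)(d-2)>0$ enters through the next lemma.

\begin{lemma}\label{cavity}
There is a smooth domain $K\subset\R^d_+$, with closure diffeomorphic to a closed ball and equal to $\R^d_+$ near $0$, with the following property. The pinned polyharmonic function $U$ in $K$ with $\lambda_{m-1}U=1$ satisfies $J:=\lambda_mU(0)>0$.
\end{lemma}

\begin{proof}
Let $q=x_d-|x|^2/2$. Then $\{q>0\}$ is a unit ball and $|\nabla q|^2+2q=1$. For this ball the solution is $q^{m-1}/(m-1)!$. We flatten the ball near $0$.

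Take $\theta\in C_c^\infty(\R^{d-1})$ with $0\le\theta\le|x'|^2/2$, and with $\theta=|x'|^2/2$ near $0$. Take a cut-off $0\le\zeta\le1$ on $\R$ equal to $1$ near $0$, and let $\Theta(x)=\theta(x')\zeta(x_d)$. For small $\tau$ put
\[
q_\tau=q+\tau^2\Theta(\cdot/\tau),\qquad K_\tau=\{q_\tau>0\},\qquad F_\tau=\bigl(q_\tau(|\nabla q_\tau|^2+2q_\tau)^{-1/2}\bigr)^{m-1}.
\]
The set $K_\tau$ has the required shape. The function $F_\tau$ is pinned, with $\lambda_{m-1}F_\tau=(m-1)!$. Let $U_\tau$ be polyharmonic in $K_\tau$ with the Dirichlet data of $F_\tau$.

Since $q^{m-1}$ has degree $2m-2$, the function $V_\tau=\tau^{-m}(U_\tau-q^{m-1})(\tau\,\cdot)$ is polyharmonic in $K_\tau/\tau$. Its data are those of $\tau^{-m}(F_\tau-q^{m-1})(\tau\,\cdot)$. As $\tau\to0$, this converges in $C_c^\infty$ to $(m-1)x_d^{m-2}(\Theta-x_d\partial_d\Theta)$, which equals $(m-1)x_d^{m-2}\theta(x')$ for small $x_d$. The domains $K_\tau/\tau$ exhaust $\R^d_+$, and their boundaries converge smoothly on bounded sets. Hence $V_\tau$ converges, with all derivatives near $0$, to the finite energy solution $V$ in $\R^d_+$ with these data. Its Fourier transform in $x'$ is
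\[
\widehat V(\xi,x_d)=(m-1)\,x_d^{m-2}(1+x_d|\xi|)\,e^{-x_d|\xi|}\,\widehat\theta(\xi).
\]

Because $(1+t)e^{-t}=1-t^2/2+O(t^3)$, the coefficient of $x_d^m$ in $V(0,x_d)$ is $\frac12(m-1)\Delta\theta(0)=\frac12(m-1)(d-1)$. In $q(0,x_d)^{m-1}$ it is $-\frac12(m-1)$. So the coefficient of $x_d^m$ in $U_\tau(0,x_d)$ tends to
\[
\tfrac12(m-1)(d-2)>0 .
\]
Take $K=K_\tau$ and $U=U_\tau/(m-1)!$ for small $\tau$.
\end{proof}

\subsection{The gain}
Let $K_1$ be the reflection of $K$ in $\partial\R^d_+$. Choose an open $(d-1)$-cube $D\subset\partial\R^d_+$, away from $\overline{K_1}$, with $|D|>2\sigma(\partial K_1)$. Choose a smooth bounded convex domain $K_2$ in the lower half-space, away from $\overline{K_1}$, whose boundary contains a neighborhood of $\overline D$ in $\partial\R^d_+$. Let $Q$ be an open cube centered at $0$ that contains $\overline{K_1}\cup\overline{K_2}$, and put $Q'=Q\cap\partial\R^d_+$. Fix $\chi\in C_c^\infty(\R^d)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline Q$.

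All sets $T$ below agree with $\R^d_+$ outside a compact subset of $Q$. Some have walls of zero thickness, and we count the two sides of a wall as different parts of the boundary. For a set $A\subset Q$ of smooth boundary points, define the \emph{gain}
\[
\G(T,A)=\int_A|\lambda_mW|\dif\sigma+\int_{\partial\R^d_+\setminus Q}\chi\,\lambda_mW\dif\sigma+\E(W,\chi Y).
\]
By \eqref{green}, $\G(\R^d_+,Q')=0$. If $T_j\to T$, then $W_{T_j}\to W_T$ in energy, and the last two terms converge.

Let $O\subset\partial\R^d_+$ be the open disk of radius $\rho$ about $0$. For small $\rho$, let $T_1=\R^d_+\cup O\cup K_1$, and let $A_1$ be the set of all smooth boundary points of $T_1$ in $Q$.

\begin{lemma}\label{window}
If $\rho$ is small, then $\G(T_1,A_1)>0$.
\end{lemma}

\begin{proof}
Let $U_1(x)=(-1)^{m-1}U(x',-x_d)$ in $K_1$. Then $\partial_d^{m-1}U_1=1$ on $O$, and $\partial_d^mU_1(0)=-J$. The function $f$ equal to $\chi Y$ in $\R^d_+$ and to $U_1$ in $K_1$ belongs to $H^m(T_1)$.

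We first cut $f$ off near the rim of $O$. Let $r$ be the distance to the rim, which has codimension two. Choose $0\le\chi_k\le1$ equal to $1$ for $r<k^{-2}$ and to $0$ for $r>k^{-1}$, with $|\nabla^j\chi_k|\le Cr^{-j}/\log k$ for $1\le j\le m$. Since $|\nabla^jf|\le Cr^{m-1-j}$ for $j<m$, we have $\chi_kf\to0$ in $H^m(T_1)$. Applying \eqref{green} to $(1-\chi_k)f$ and letting $k\to\infty$ gives
\begin{equation}\label{lowergain}
\G(T_1,A_1)\ge-\int_{T_1}\nabla^mW\cdot\nabla^m(f-\chi Y)=-\int_{K_1}\nabla^mW\cdot\nabla^mU_1 .
\end{equation}

Write $W=Y_++Z$, with $Z\in\HH(T_1)$. For $\varphi\in\HH(T_1)$,
\[
\E(Z,\varphi)=-\E(Y_+,\varphi)=\int_O\partial_d^{m-1}\varphi .
\]
Thus $\|Z\|^2=\int_O\partial_d^{m-1}Z$. Testing with a fixed bump rescaled to $B_\rho\subset T_1$ shows that $\|Z\|\ge c\rho^{d/2}$. The Dirichlet data of $Z$ vanish on the flat annulus $\rho<|x'|<2\rho$. So the Poincar\'e and trace inequalities in $B_{2\rho}\cap\R^d_+$ give
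\[
\int_O|\partial_d^jZ|\le C\rho^{m-1-j+d/2}\|Z\|,\qquad j\le m-1 .
\]

Now integrate by parts in $K_1$, and move tangential derivatives onto $U_1$. We obtain
\[
\int_{K_1}\nabla^mZ\cdot\nabla^mU_1=\sum_{j=0}^{m-1}\int_Ob_j\,\partial_d^jZ ,
\]
where the $b_j$ are smooth and independent of $\rho$, and $b_{m-1}=\partial_d^mU_1=-J+O(\rho)$ on $O$. The right side of \eqref{lowergain} is therefore at least
\[
J\|Z\|^2-C\rho^{1+d/2}\|Z\|\ge\|Z\|\,\rho^{d/2}(cJ-C\rho),
\]
which is positive for small $\rho$.
\end{proof}

\subsection{Proof of Proposition \ref{block}}
Call a pair $(T,A)$ \emph{good} if $\G(T,A)>0$ and $\sigma(A)<|Q'|$. We construct a good pair and then improve its geometry.

\smallskip\noindent\emph{Step 1: Reducing the area.}
Since $d-1\ge2$, there are open sets $O_k\Subset D$, with closures diffeomorphic to closed $(d-1)$-balls, such that $1_{D\setminus O_k}\to1/4$ weakly in $L_2(D)$. For example, take a comb of $k$ evenly spaced parallel slabs of relative width $3/4$, joined by a thin spine, and round its corners. Let $T_{2,k}=T_1\cup O_k\cup K_2$. Let $A_{2,k}$ consist of $A_1\setminus\overline D$ and both sides of $D\setminus\overline{O_k}$. Then
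\[
\sigma(A_{2,k})\to\sigma(A_1)-|D|/2\le|Q'|+\sigma(\partial K_1)-|D|/2<|Q'| .
\]

We have $T_{2,k}\to T_1\cup K_2$. Indeed, for a weakly convergent sequence of elements of $\HH(T_{2,k})$, the traces on $D$ of order less than $m$ converge strongly in $L_2(D)$. They vanish on $D\setminus O_k$, so their limits vanish on $D$. Hence $W_k=W_{T_{2,k}}$ converges to $W=W_{T_1}$, and $\lambda_mW_k\to\lambda_mW$ locally uniformly on $A_1\setminus\overline D$.

For $\varphi\in C_c^\infty(D)$ with $|\varphi|\le1$, put $f=\varphi(x')\zeta(x_d)Y$, where $\zeta$ is a cut-off with small support. The logarithmic cut-off argument of Lemma \ref{window} gives
\[
\int_{A_{2,k}\cap D}|\lambda_mW_k|\dif\sigma\ge-\E(W_k,f)\longrightarrow-\E(W,f)=\int_D\varphi\,\lambda_mW\dif\sigma .
\]
Therefore $\liminf\G(T_{2,k},A_{2,k})\ge\G(T_1,A_1)$. For a fixed large $k$ we obtain a good pair $(T_2,A_2)$.

\smallskip\noindent\emph{Step 2: Thickening the walls.}
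Replace $A_2$ by a compact subset for which the pair is still good. Shrink both cavities and both windows slightly. Join each cavity to $\R^d_+$ by a short straight neck through its window, and round the corners. The result is a half-space with two smooth balls attached along necks. It is thus a model, given by a diffeomorphism supported in $Q$. These models can be chosen to exhaust $T_2$ from inside, with boundaries converging smoothly near $A_2$. So one of them forms a good pair $(T,A)$ with the corresponding subset of its boundary.

\smallskip\noindent\emph{Step 3: Flattening.}
We may assume that $A$ is a finite union of disjoint closed patches. Each is a graph $x_d=\theta(x')$ over a cube, in suitably rotated coordinates. Fix $\eta>0$, and divide each cube into cells of side approximately $h$. Using a rescaled cut-off supported in each cell, replace $\theta$ by its tangent affine function on a concentric subcell of relative volume $1-\eta$. The new function $\theta_h$ satisfies $|\nabla^j(\theta_h-\theta)|\le C_{\eta,j}h^{2-j}$. We get models $T_h\to T$ and sets $A_h$ with $\sigma(A_h)\to\sigma(A)$ as $h\to0$. Write $W_h=W_{T_h}$.

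Let $f=a(x)(x_d-\theta)^{m-1}$, with $a$ smooth and supported near an interior part of one patch, and put
\[
f_h=a(x)\bigl(x_d-\theta-(\theta_h-\theta)\,\zeta((x_d-\theta)/h)\bigr)^{m-1}.
\]
Then $f_h$ is pinned on $\partial T_h$, and $\sup|\lambda_{m-1}f_h|\le\sup|\lambda_{m-1}f|+O(h)$. The difference $f_h-f$ is supported in a layer of thickness $O(h)$, where $\nabla^m(f_h-f)$ is bounded. So $\E(W_h,f_h)\to\E(W,f)$. By \eqref{green}, and summing over the patches,
\[
\liminf_{h\to0}\G(T_h,A_h)\ge\G(T,A).
\]

To discard the curved parts of $A_h$ we use Rellich's identity. Fix a smooth, compactly supported vector field $X$ such that, on $\partial T_h$ for small $h$, we have $X\cdot\nu\ge0$ everywhere and $X\cdot\nu\ge1/2$ in $Q$. The function $X\cdot\nabla W_h$ is pinned. By \eqref{green} and the divergence theorem,
\[
\int X\cdot\nu\,|\lambda_mW_h|^2\dif\sigma=-\E(W_h,X\cdot\nabla W_h)=\frac12\int X\cdot\nu\,|\lambda_mW_h|^2\dif\sigma+O\bigl(\|W_h\|^2_{H^m(\supp X)}\bigr).
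\]
So $\limsup_{h\to0}\|\lambda_mW_h\|_{L_2(A_h)}$ is bounded independently of $\eta$. The curved parts therefore contribute $O(\eta^{1/2})$ to the gain. Taking $\eta$ and then $h$ small, we obtain a good pair $(T,A)$ in which $T$ is a model and $\partial T$ is flat near every point of $A$.

\smallskip\noindent\emph{Step 4: A rigid parametrization.}
We may assume that $A$ is a finite union of disjoint closed congruent $(d-1)$-cubes $S_i$. Since $\sigma(A)<|Q'|$, we may take them so small that $Q'$ contains disjoint congruent copies $S_i'$. Let $R_i$ be an orientation preserving rigid motion which takes $S_i'$ to $S_i$ and, near $S_i'$, takes $\R^d_+$ to $T$. Write $T=\Psi_0(\R^d_+)$, with $\Psi_0$ supported in $Q$.

The maps $\Psi_0^{-1}R_i$ embed the cubes $S_i'$ disjointly in $Q'$, preserving orientation. The set $Q'$ is connected and has dimension at least two. By the disk theorem and the uniqueness of tubular neighborhoods \cite[Chapters 4 and 8]{Hi}, there is a diffeomorphism $\Theta$, supported in $Q$ and preserving $\R^d_+$, that equals $\Psi_0^{-1}R_i$ near each $S_i'$. Put $\Psi=\Psi_0\Theta$. Then $T=\Psi(\R^d_+)$, and $\Psi^{-1}$ is rigid near $A$ and outside $\overline Q$.

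Choose a smooth $\varphi$ on $\partial T$ with $|\varphi|\le1$ and support in $A\cup(\partial\R^d_+\setminus\overline Q)$, equal to $1$ wherever $\chi\ne1$. We take it close in $L_1$ to $\operatorname{sgn}\lambda_mW$ on $A$, and to $1$ outside $Q$. Let $f\in C_c^\infty(\R^d)$ be pinned with $\lambda_{m-1}f=\chi\varphi$, and put $F=f-\chi Y$. Then $\lambda_{m-1}(Y+F)=\varphi$. By \eqref{green}, $-\E(W,F)$ is as close as we wish to $\G(T,A)>0$. A dilation brings the supports of $\Psi$, $F$ and $\chi$ into $B_1$.\qed

\section{The counterexample}\label{S6}

Fix $\Psi,T,W,F,\gamma$ from Proposition \ref{block}, and the cut-off $\chi\in C_c^\infty(B_1)$ from its proof.

\subsection{Inserting many copies}
Let $\Omega$ be a smooth bounded domain, let $\psi\in C_c^\infty(\Omega)$, and let $w=G_\Omega\psi$. Suppose that $\Omega$ coincides with $\R^d_+$ near a closed cube $S\subset\partial\R^d_+$, and that $a\le\lambda_mw\le2a$ on $S$ for some $a>0$. Given $L\ge4$, divide $S$ into $n$ cubes of side $2L\epsilon$, with centers $x_i$. Let $\Psi_\epsilon$ equal $x_i+\epsilon\Psi((x-x_i)/\epsilon)$ on each $B(x_i,\epsilon)$, and the identity elsewhere. Put
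\[
\Omega_\epsilon=\Psi_\epsilon(\Omega),\qquad w_\epsilon=G_{\Omega_\epsilon}\psi,\qquad F_\epsilon=\epsilon^{m-1}\sum_iF\bigl((\cdot-x_i)/\epsilon\bigr).
\]

\begin{lemma}\label{insert}
There are $L$ and $c_0>0$, depending only on the building block, such that $\|w_\epsilon-w\|\to0$ and
\[
\liminf_{\epsilon\to0}\bigl(-\E(w_\epsilon,F_\epsilon)\bigr)\ge c_0\,a\,|S| .
\]
\end{lemma}

\begin{proof}
Given $\eta>0$, choose $W_\eta\in(1-\chi)Y_++C_c^\infty(T)$ with $\|W-W_\eta\|\le\eta$. Choose $L$ so that $W_\eta=Y_+$ outside $B_{L/2}$. Let $\zeta\in C_c^\infty(B_L)$ equal $1$ near $\overline{B_{L/2}}$, with $|\nabla^j\zeta|\le C_jL^{-j}$.

Let $a_i=\lambda_mw(x_i)$. In the coordinates $z=(x-x_i)/\epsilon$ we have $w=\epsilon^m(a_iY_++r_i)$ on $B_L$. Here $r_i$ has zero Dirichlet data on $\partial\R^d_+$, and $r_i=O(\epsilon)$ in $H^m(B_L)$, uniformly in $i$. Define $\tilde w\in H^m_0(\Omega_\epsilon)$ by
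\[
\tilde w=\epsilon^m\bigl(a_iW_\eta+(1-\zeta)r_i\bigr)\quad\text{on }B(x_i,L\epsilon),\qquad \tilde w=w\quad\text{elsewhere}.
\]

Let $\varphi\in C_c^\infty(\Omega_\epsilon)$, and let $\zeta_i$ be the rescaled copies of $\zeta$. Then $\varphi_0=(1-\sum\zeta_i)\varphi$ belongs to $C_c^\infty(\Omega)$, so $\E(w_\epsilon,\varphi)=\int\psi\varphi=\E(w,\varphi_0)$. Hence $\E(\tilde w-w_\epsilon,\varphi)$ is a sum of contributions from the balls $B(x_i,L\epsilon)$. Computed in the $z$ coordinates, the $i$th contribution is $\epsilon^{d-m}$ times
\[
a_i\,\E(W_\eta,\zeta\varphi)+O(\epsilon)\|\nabla^m\varphi\|_{L_2(B_L)} .
\]
We have $\E(W,\zeta\varphi)=0$. Also $\|\zeta\varphi\|\le C\|\nabla^m\varphi\|_{L_2(B_L)}$ with $C$ independent of $L$, since $\varphi$ vanishes on the lower half of $B_L\setminus B_1$. Summing with the Cauchy--Schwarz inequality gives
\[
\|w_\epsilon-\tilde w\|\le\bigl(Ca\eta+O(\epsilon)\bigr)(n\epsilon^d)^{1/2}.
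\]

Now $n\epsilon^{d-1}=|S|(2L)^{1-d}$, and $\|\tilde w-w\|^2=O(n\epsilon^d)$. Thus $\|w_\epsilon-w\|\to0$. Moreover $\|F_\epsilon\|=(n\epsilon^{d-2})^{1/2}\|F\|$, and
\[
-\E(\tilde w,F_\epsilon)=-\epsilon^{d-1}\E(W_\eta,F)\sum_ia_i .
\]
It follows that $-\E(w_\epsilon,F_\epsilon)\ge a\,n\epsilon^{d-1}(\gamma-C\eta)-O(\epsilon)$, with $C$ depending only on the building block. Choose $\eta=\gamma/(2C)$.
\end{proof}

\subsection{Proof of Theorem \ref{space}}
Let $\Omega_0$ be a smooth bounded convex domain whose boundary contains a relatively open flat piece $\Sigma$. Take a pinned $f_0$ with $\lambda_{m-1}f_0\not\equiv0$ supported in $\Sigma$. Then $D^\beta u_{f_0}\not\equiv0$ for some $|\beta|=m-1$. Choose $\psi_0\in C_c^\infty(\Omega_0)$ such that $\psi=D^\beta\psi_0$ satisfies $\int u_{f_0}\psi\ne0$, and let $K=\supp\psi_0$. All modifications and all boundary data below are supported away from $K$.

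Let $\Lambda_0$ be the bi-Lipschitz constant of $\Psi$. Consider compactly supported diffeomorphisms $\Phi$ with $|D\Phi|,|D\Phi^{-1}|\le\Lambda_0$. Let $A(\Phi)$ be the set of points of $\Phi(\Sigma)$ near which $\Phi^{-1}$ is a rigid motion, and define
\[
\mathcal M(\Phi)=\int_{A(\Phi)}|\lambda_mw|\dif\sigma,\qquad w=G_{\Phi(\Omega_0)}\psi .
\]
By \eqref{dual} and \eqref{green}, $\mathcal M(\mathrm{id})>0$.

\smallskip\noindent\emph{Claim.} If $\mathcal M=\mathcal M(\Phi)>0$, there is $\Phi'$ in the same class, as close to $\Phi$ as we wish in the uniform norm, with $\mathcal M(\Phi')\ge(1+c_0/8)\mathcal M$.

\smallskip
The boundary is flat near each point of $A(\Phi)$. Choose finitely many disjoint closed cubes $S_j\subset A(\Phi)$, signs $e_j$ and numbers $a_j>0$ such that
\[
a_j<e_j\lambda_mw<2a_j\ \text{ on }S_j,\qquad \sum_ja_j|S_j|\ge\mathcal M/4 .
\]
Choose a pinned $f$ such that $\lambda_{m-1}f$ is supported in $A(\Phi)$, $|\lambda_{m-1}f|\le1$, and $-\E(w,f)>(1-c_0/8)\mathcal M$. We can arrange that $f=e_jY$ near $S_j$, in coordinates adapted to that cube.

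Apply Lemma \ref{insert} to the cubes one after another, with $e_j\psi$ in place of $\psi$, each time taking $\epsilon_j$ sufficiently small. Each insertion changes $w$ arbitrarily little in energy, and changes $\lambda_mw$ arbitrarily little on the remaining cubes. Let $\Phi'$ be $\Phi$ followed by these insertions. Put $f'=f+\sum_je_jF_{\epsilon_j}$ and $w'=G_{\Phi'(\Omega_0)}\psi$. We obtain
\[
-\E(w',f')\ge(1-c_0/8)\mathcal M+c_0\mathcal M/4 .
\]
By parts (1) and (2) of Proposition \ref{block}, $f'$ is pinned on the new boundary, $|\lambda_{m-1}f'|\le1$, and $\lambda_{m-1}f'$ is supported in $A(\Phi')$. So \eqref{green} gives the lower bound for $\mathcal M(\Phi')$. The insertions take place only where $\Phi^{-1}$ is rigid. Hence at each point $D\Phi'$ equals either $D\Phi$ or a value of $D\Psi$ multiplied by orthogonal matrices, and the bound $\Lambda_0$ persists. This proves the claim.

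Iterating the claim gives maps $\Phi_n$ with $\mathcal M(\Phi_n)\to\infty$. Let $\Omega_n=\Phi_n(\Omega_0)$. At stage $n$, use the construction following \eqref{green} to choose $f_n\in C_c^\infty(\R^d\setminus K)$ with
\[
\|f_n\|_{C^{m-1}(\R^d)}\le1,\qquad -\E(G_{\Omega_n}\psi,f_n)\ge c\,\mathcal M(\Phi_n),
\]
where $c$ depends only on $m$ and $d$. By case (ii) of Section \ref{S2}, there is $t_n\in(0,2^{-n})$ with the following property. Replacing $\Omega_n$ by $\Phi(\Omega_0)$ changes $\E(G_{\Omega_n}\psi,f_n)$ by at most $1$ whenever $\Phi$ is $\Lambda_0$-bi-Lipschitz and $\|\Phi-\Phi_n\|_\infty\le t_n$. Make all later modifications so small that their total displacement is at most $t_n$.

The maps $\Phi_n$ then converge uniformly to a bi-Lipschitz map $\Phi$ of $\R^d$. Since $\Omega_0$ is a bi-Lipschitz ball, so is $\Omega=\Phi(\Omega_0)$. For the solutions in $\Omega$, \eqref{dual} gives
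\[
(-1)^{m-1}\int\psi_0\,D^\beta u_{f_n}=-\E(G_\Omega\psi,f_n)\ge c\,\mathcal M(\Phi_n)-1\longrightarrow\infty .
\]
Thus $\sup_K|\nabla^{m-1}u_{f_n}|\to\infty$. Finally, $\|Nh\|_{L_p(\Gamma)}\ge c(K,p)\sup_K|h|$ for all $0<p\le\infty$, so \eqref{Dp} fails for every $p$.\qed

\section{Concluding remarks}

\subsection{Layer potentials in higher dimensions}
Let $\Omega$ and $\psi$ be as in the proof of Theorem \ref{space}, let $\phi$ be the fundamental solution of $(-\Delta)^m$, and take the smooth data $f=\phi*\psi$. The solution is $u_f=f-G\psi=\phi*\mu$, where $\mu=\psi-(-\Delta)^mG\psi$ is a distribution supported on $\Gamma$. We have $\langle\mu,f_n\rangle=-\E(G\psi,f_n)\to\infty$, although the $f_n$ are bounded in $C^{m-1}$. So $\mu$ is not a combination of derivatives of order at most $m-1$ of finite measures. In contrast with Corollary \ref{layers}, this layer potential solution does not have integrable densities.

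\subsection{The range of exponents}
Theorem \ref{plane} gives $p_0=2/\theta$, where $\theta$ is the exponent in \eqref{Ainf}. This threshold depends on harmonic measure alone and is the same for all $m$. It is not optimal in general, since on Lipschitz domains $p=2$ is allowed. We have not determined the best range in terms of the chord-arc constant.

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Maximum theorems for solutions of higher order elliptic equations, \emph{Bull. Amer. Math. Soc.} 66 (1960).
\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, \emph{Comm. Pure Appl. Math.} 12 (1959).
\bibitem{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa, Harmonic measure and quantitative connectivity: geometric characterization of the $L^p$-solvability of the Dirichlet problem, \emph{Invent. Math.} 222 (2020).
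\bibitem{BM} A. Barton and S. Mayboroda, Higher-order elliptic equations in non-smooth domains: a partial survey, in \emph{Harmonic Analysis, Partial Differential Equations, Complex Analysis, Banach Spaces, and Operator Theory}, Vol. 1, Springer, 2016.
\bibitem{Da} B. Dahlberg, Estimates of harmonic measure, \emph{Arch. Rational Mech. Anal.} 65 (1977).
\bibitem{DKPV} B. Dahlberg, C. Kenig, J. Pipher and G. Verchota, Area integral estimates for higher order elliptic equations and systems, \emph{Ann. Inst. Fourier} 47 (1997).
\bibitem{DKV} B. Dahlberg, C. Kenig and G. Verchota, The Dirichlet problem for the biharmonic equation in a Lipschitz domain, \emph{Ann. Inst. Fourier} 36 (1986).
\bibitem{DJ} G. David and D. Jerison, Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals, \emph{Indiana Univ. Math. J.} 39 (1990).
\bibitem{Ha} T. Hangelbroek, On a polyharmonic Dirichlet problem and boundary effects in surface spline approximation, arXiv:1708.09017.
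\bibitem{HL} T. Hangelbroek and A. Lauve, The polyharmonic Dirichlet problem and path counting, arXiv:1305.5063.
\bibitem{Hi} M. Hirsch, \emph{Differential Topology}, Springer, 1976.
\bibitem{HMM} S. Hofmann, J. M. Martell and S. Mayboroda, Transference of scale-invariant estimates from Lipschitz to nontangentially accessible to uniformly rectifiable domains, \emph{Anal. PDE} 17 (2024).
\bibitem{HMT} S. Hofmann, M. Mitrea and M. Taylor, Singular integrals and elliptic boundary problems on regular Semmes--Kenig--Toro domains, \emph{Int. Math. Res. Not.} (2010).
\bibitem{JK1} D. Jerison and C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains, \emph{Adv. Math.} 46 (1982).
\bibitem{JK2} D. Jerison and C. Kenig, Hardy spaces, $A_\infty$, and singular integrals on chord-arc domains, \emph{Math. Scand.} 50 (1982).
\bibitem{La} M. Lavrentiev, Boundary problems in the theory of univalent functions, \emph{Mat. Sb.} 1(43) (1936).
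\bibitem{MM} S. Mayboroda and V. Maz'ya, Regularity of solutions to the polyharmonic equation in general domains, \emph{Invent. Math.} 196 (2014).
\bibitem{MR} V. Maz'ya and J. Rossmann, On the Agmon--Miranda maximum principle for solutions of strongly elliptic equations in domains of $\R^n$ with conical points, \emph{Ann. Global Anal. Geom.} 10 (1992).
\bibitem{Mi} C. Miranda, Formule di maggiorazione e teorema di esistenza per le funzioni biarmoniche di due variabili, \emph{Giorn. Mat. Battaglini} 78 (1948).
\bibitem{PV1} J. Pipher and G. Verchota, Dilation invariant estimates and the boundary G\aa rding inequality for higher order elliptic operators, \emph{Ann. of Math.} 142 (1995).
\bibitem{PV2} J. Pipher and G. Verchota, Maximum principles for the polyharmonic equation on Lipschitz domains, \emph{Potential Anal.} 4 (1995).
\bibitem{Se} S. Semmes, Analysis vs. geometry on a class of rectifiable hypersurfaces in $\R^n$, \emph{Indiana Univ. Math. J.} 39 (1990).
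\bibitem{Sh} Z. Shen, Necessary and sufficient conditions for the solvability of the $L^p$ Dirichlet problem on Lipschitz domains, \emph{Math. Ann.} 336 (2006).
\bibitem{Tu} P. Tukia, The planar Sch\"onflies theorem for Lipschitz maps, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 5 (1980).
\bibitem{Ve} G. Verchota, The Dirichlet problem for the polyharmonic equation in Lipschitz domains, \emph{Indiana Univ. Math. J.} 39 (1990).
\bibitem{Wo} T. Wolff, Counterexamples with harmonic gradients in $\R^3$, in \emph{Essays on Fourier Analysis in Honor of Elias M. Stein}, Princeton Univ. Press, 1995.
\end{thebibliography}
\end{document}
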